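\documentclass[12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newcommand{\ip}[1]{\left\langle #1 \right\rangle}
\newcommand{\hook}{\mathbin{\lrcorner}}
\newcommand{\N}{\nabla}
\newcommand{\del}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\YM}{\mathcal{YM}}
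\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Rc}{Rc}

\begin{document}

\title{Smooth singularity models for the Yang-Mills flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every dimension $n \geq 4$, every singularity of Yang-Mills flow, at finite or infinite time, has a smooth nonflat blowup limit which is a Yang-Mills connection on $\bR^n$ or a shrinking soliton. At a finite time singular point, either a smooth Yang-Mills connection bubbles off or all tangent flows are smooth. No assumption is made on the blowup rate, the tangent flows or the size of the singular set.
\end{abstract}
\maketitle

\section{Introduction}

Let $E \to (M^n,g)$ be a Euclidean vector bundle over a closed Riemannian manifold. The Yang-Mills flow deforms a metric connection $A$ on $E$ by
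\[
\frac{\del A}{\del t} = - D_A^* F_A .
\]
Solutions exist for all time if $n \leq 4$ \cite{Rade,WalLTE}, and can become singular in finite time if $n \geq 5$ \cite{Naito,Gastel}. There are two natural kinds of model for a singularity. A \emph{soliton} is a smooth nonflat solution on $\bR^n \times (-\infty,0)$ with $D^*F = \frac{x}{2t} \hook F$. An \emph{entire Yang-Mills connection} will mean a smooth nonflat Yang-Mills connection on $\bR^n$ with bounded curvature and $\int_{B_R}|F|^2 = O(R^{n-4})$.

Weinkove \cite{Weinkove} showed that type I singularities are modeled on solitons, and Kelleher and Streets \cite{KSent} asked what happens at arbitrary singularities. In \cite{KS}, following work of Lin and Wang \cite{LW} on harmonic map flow, they proved that either a Yang-Mills connection on $S^4$ bubbles off or the parabolic rescalings converge in $H^{1,2}$ to a solution of the soliton equation. This solution is only known to be smooth away from a closed set. It may be a static singular cone, and then it does not describe the region of large curvature. At infinite time, bubbles have been found at $\mathcal H^{n-4}$-almost every singular point \cite{HT,WalUhl}, which gives nothing if the singular set is smaller. In the other direction, rescaling at the maximum of the curvature always gives a smooth ancient solution, but not obviously a static or self-similar one.

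In this paper we show that one can always have both properties. Our first result is a bubbling theorem for sequences of solutions. Its local form is Theorem \ref{t:local}.

\begin{thm}\label{t:seq}
Let $n\geq 4$, and let $\{A^i\}$ be smooth solutions to Yang-Mills flow on $M \times [-1,0]$ with uniformly bounded energy. After passing to a subsequence there are a closed set $\Sigma \subset M \times (-1,0)$, off which the curvatures are locally uniformly bounded, and a set $\Sigma' \subset \Sigma$ of $\sigma$-finite $(n-4)$-dimensional parabolic Hausdorff measure, such that at every point of $\Sigma \setminus \Sigma'$ some blowup sequence converges smoothly to an entire Yang-Mills connection. If $\del_t A^i \to 0$ in $L^2$ then $\Sigma'$ is empty.
\end{thm}

The second result says that such bubbling is the only way in which a tangent flow can fail to be smooth.

\begin{thm}\label{t:finite}
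Let $n \geq 4$, let $A$ be a smooth solution to Yang-Mills flow on $M \times [0,T)$ with $T<\infty$, and suppose the curvature is unbounded in every neighborhood of $(x_0,T)$. Then at least one of the following holds.
\begin{enumerate}
\item A blowup sequence based at points $(x_j,t_j) \to (x_0,T)$ converges smoothly on $\bR^n \times \bR$ to an entire Yang-Mills connection.
\item Every blowup sequence based at $(x_0,T)$ has a subsequence converging smoothly on $\bR^n \times (-\infty,0)$ to a soliton.
\end{enumerate}
\end{thm}

\begin{cor}\label{c:all}
Let $A$ be a maximal solution to Yang-Mills flow on $M^n$, $n \geq 4$. Either $A$ exists for all time with bounded curvature, and subconverges smoothly to a Yang-Mills connection on $M$, or some blowup sequence converges smoothly to a soliton or to an entire Yang-Mills connection.
\end{cor}

Here smooth convergence is on compact sets and modulo gauge. Entire connections which do not come from $S^4$ have to be allowed. For $n \geq 11$ there are equivariant solutions on $\bR^n$ which blow up by concentrating such a connection \cite{BDG}, and for $n \geq 10$ there are no equivariant solitons \cite{BW}. The preprint \cite{CCH} asserts that on a closed manifold some smooth blowup limit at a finite time is always a soliton. We do not use that assertion, whose local analogue is incompatible with these examples. We also do not claim that every smooth blowup limit is static or self-similar.

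The general structure theorems for mean curvature flow \cite{Ilmanen}, harmonic map flow \cite{LW} and Ricci flow \cite{Bamler} likewise produce possibly singular solitons, and we know of no analogue of Theorem \ref{t:finite} for those flows in arbitrary dimension. The closest results seem to be for the semilinear heat equation, where steady states have been extracted from radial type II solutions by Matano and Merle \cite{MM}, and from entire solutions with subcritical exponent by Quittner \cite{Quittner}.

The difficulty is that the dissipation $\iint |\del_t A|^2$ is supercritical. Suppose smooth solutions converge to a static cone which is singular along a plane of codimension $d$. If $d \leq 6$, a slicing argument in the manner of \cite{LW,Tian} finds points where the dissipation is small at all scales. If $d \geq 7$ this fails. The region of large curvature could oscillate forever, fed by a negligible flux of energy from larger scales, as may happen in extended gradient systems \cite{GS}.

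We rule this out by contradiction. If no entire connection bubbles off, then near a cone of least density the flow is almost conical wherever it is almost static (\S\ref{s:cones}). A \L ojasiewicz inequality shows that the cone does not change from one scale to another (\S\ref{s:drift}). The normalized time derivative then converges to a solution of the linearized flow on this cone. In \S\ref{s:compare} we compare the connections at two different times, and prove an estimate which gains two powers of the distance to the singular plane. This forces the limit to decay so quickly at the plane that it vanishes, by a Liouville theorem (\S\ref{s:linear}). Inserted into a relative energy identity, the same estimate shows that the limit cannot vanish (\S\ref{s:proofs}).

Several ingredients are adapted from elsewhere. The use of a \L ojasiewicz inequality along a singular set without gaps is due to Simon \cite{Simon95}. The stopping time construction in \S\ref{s:compare} is in the spirit of the neck regions of Naber and Valtorta \cite{NV}. The estimates of \S\ref{s:linear} are of the kind familiar for edge operators \cite{Mazzeo}, and the relative energy method goes back to Dafermos \cite{Dafermos}.

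\section{Background}

In this section we fix notation and collect the known estimates which we need.

\subsection{Notation and conventions}

We use the inner product $\ip{X,Y} = \tr (X^*Y)$ on $\End E$, sum over repeated indices, and set
\[
|F|^2 = \sum_{a<b}|F_{ab}|^2, \qquad e = \tfrac12 |F|^2, \qquad v = \del_t A .
\]
Along the flow one has
\begin{equation}\label{e:energy}
v_b = \N_a F_{ab}, \qquad \N_a v_a = 0, \qquad \del_t e = \N_a \ip{F_{ab},v_b} - |v|^2,
\end{equation}
and, for every vector field $X$ with sufficient decay,
\begin{equation}\label{e:stat}
\int \big( e \divg X - \ip{F_{ac},F_{bc}} \N_a X_b \big) = \int \ip{v, X \hook F}.
\end{equation}
For one-forms with values in a bundle with time dependent connection $\N$ and curvature $\FF$, put
\[
(\LL w)_a = \del_t w_a - \Delta w_a - 2 \FF_{ab} w_b + \Rc_{ab} w_b .
\]
Then $\LL v = 0$ for the connection induced by $A$ on $\End E$.

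For $z = (x,t)$ let $|z| = \max\{|x|,|t|^{1/2}\}$ and $P_r(z) = B_r(x) \times (t-r^2,t+r^2)$. The \emph{regularity scale} and the \emph{dissipation} are
\[
\varrho(z) = \sup \{ r \mid |F| \leq r^{-2} \text{ on } P_r(z) \}, \qquad \DD(z,r) = r^{4-n} \iint_{P_r(z)} |v|^2 .
\]
The function $\varrho$ is $1$-Lipschitz for the parabolic distance.

\subsection{Monotonicity formulas}

Let $G_{x,r} = \exp(-\dist(x,\cdot)^2/4r^2)$, multiplied on $M$ by the square of a fixed cutoff function supported inside the injectivity radius, and set
\[
\Phi(x,t,r) = r^{4-n} \int e(\cdot,t)\, G_{x,r}.
\]
The following facts can be found in \cite{Hamilton,HT,Weinkove} and \cite[\S 2]{WalUhl}. They hold for small radii and at times bounded away from the initial time, with constants depending only on that time margin, on $E \to M$, and on a bound for the energy.

\begin{enumerate}
\item[(a)] (Monotonicity) For $r \leq R$, in normal coordinates $y$ centered at $x$,
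\begin{equation}\label{e:mono}
\begin{split}
\Phi(x,t-r^2,r) &+ c \int_r^R \lambda^{5-n} \int_{M \times \{t-\lambda^2\}} \Big| v - \frac{y \hook F}{2\lambda^2} \Big|^2 G_{x,\lambda}\, dV d\lambda \\
&\leq e^{CR}\, \Phi(x,t-R^2,R) + CR .
\end{split}
\end{equation}
Together with \eqref{e:energy} this gives a constant $\Lambda$ such that for all $r$,
\begin{equation}\label{e:morrey}
r^{4-n} \int_{B_r(x)} |F|^2 \leq \Lambda, \qquad \DD(z,r) \leq \Lambda .
\end{equation}
\item[(b)] ($\ep$-regularity) There is $\ep_*>0$ such that $\Phi(x,t,r) < \ep_*$ implies $|F| \leq Cr^{-2}$ on $B_{r/2}(x) \times [t + r^2/2, t+r^2)$.
\item[(c)] (Compactness) A curvature bound gives interior bounds on all derivatives of curvature. Hence, by \cite{Uhlenbeck} and \cite[\S 4.4]{DK}, a sequence of solutions with locally bounded curvature subconverges smoothly on compact sets after time independent bundle isomorphisms.
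\end{enumerate}
Since $\LL v = 0$, interior estimates also give
\begin{equation}\label{e:interior}
|v(z)|^2 \leq C r^{-6} \DD(z,r) \quad \text{for } r \leq \varrho(z).
\end{equation}
Lastly, on $\bR^n$, taking $X = (\cdot - x) G_{x,r}$ in \eqref{e:stat} and using Young's inequality yields a monotonicity formula at fixed time:
\begin{equation}\label{e:ellmono}
r \del_r \Phi(x,t,r) \geq \tfrac14 r^{2-n} \int |(\cdot - x) \hook F|^2 G_{x,r} - r^{6-n} \int |v|^2 G_{x,r}.
\end{equation}

\subsection{Blowup constructions}

The \emph{rescaling} of $A$ at $(z_0,\lambda)$ is $\lambda A(x_0 + \lambda x, t_0 + \lambda^2 t)$. It is a solution on $(M,\lambda^{-2}g)$, which we view in normal coordinates centered at $x_0$. A \emph{blowup sequence} consists of rescalings, with $\lambda_j \to 0$, of smooth solutions with uniformly bounded energy, at times bounded away from their initial times. Along such a sequence the metrics converge to the Euclidean metric, \eqref{e:morrey} holds uniformly, and the errors in \eqref{e:mono} and \eqref{e:ellmono} tend to zero for bounded radii.

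A \emph{further blowup} of a blowup sequence consists of rescalings of a subsequence at $(z_j,\lambda_j)$ with $z_j \to 0$ and $\lambda_j \to 0$. The time intervals of a further blowup exhaust $\bR$ as soon as those of the original sequence contain $(-1,1)$. We pass to subsequences freely, and usually drop the index $j$ from $F$, $v$, $\varrho$, $\DD$ and $\Phi$.

\section{Static limits and cones of least density}\label{s:cones}

The results of the introduction are consequences of the following statement.

\begin{thm}\label{t:local}
Let $\{A^j\}$ be a blowup sequence, defined for $|t|<1$, with $\DD(0,1) \to 0$ and $\varrho(0) \to 0$. Then some further blowup converges smoothly to an entire Yang-Mills connection.
\end{thm}

The proof occupies the rest of the paper. We fix such a sequence and make the standing assumption that
\begin{equation}\label{H}
\text{no further blowup converges to an entire Yang-Mills connection.} \tag{H}
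\end{equation}
In this section we use \eqref{H} to construct a further blowup which converges to a cone with a controlled rate of dissipation.

\subsection{Static limits}

Call a further blowup \emph{static} if $v \to 0$ in $L^2_{loc}(\bR^{n+1})$. By \eqref{e:energy} the measures $e\,dV$ then subconverge, locally uniformly in $t$, to a time independent measure $\mu$. So $\Phi(x,t,r)$ converges locally uniformly to a function $\Phi(x,r)$. By (b) and (c), off the closed set
\[
\Sigma = \{ x \mid \Phi(x,r) \geq \ep_* \text{ for all } r \}
\]
the solutions converge smoothly to a Yang-Mills connection. The functions $\varrho$ converge to a time independent function, possibly infinite, with zero set $\Sigma$.

We call these data a \emph{static limit}, and call it \emph{trivial} if $\mu=0$. By a diagonal argument, the set of static limits is sequentially compact and invariant under translations and dilations. Rescaling the sequence of Theorem \ref{t:local} at $(0,\lambda_j)$, with $\lambda_j \to 0$ slowly, gives a static limit with $0 \in \Sigma$.

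Averaging \eqref{e:ellmono} in time shows that for a static limit $\Phi(x,r)$ is nondecreasing in $r$. If it is constant, then $(\cdot - x) \hook F \to 0$ in $L^2_{loc}$, and \eqref{e:stat}, applied to compactly supported multiples of the field $\cdot - x$, shows that $\mu$ is homogeneous of degree $n-4$ about $x$. Define
\[
\theta = \inf \Big\{ \lim_{r \to 0} \Phi(x,r) \Big\} \geq \ep_*,
\]
where the infimum is over all static limits and all $x \in \Sigma$. Let $\sC$ be the set of nontrivial static limits with $\Phi \leq \theta$ everywhere.

\begin{lemma}\label{l:cones}
The set $\sC$ is nonempty. For each $\bC \in \sC$ the singular set is an affine subspace, of some dimension $k$ and codimension $d \geq 4$, which we call the \emph{spine}. The connection is the pullback of a Yang-Mills connection on the normal sphere $S^{d-1}$. Moreover
\begin{equation}\label{e:comparable}
c_0 \dist(\cdot,\Sigma) \leq \varrho \leq \dist(\cdot,\Sigma)
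\end{equation}
with $c_0>0$ independent of $\bC$, and $k$ is locally constant on $\sC$.
\end{lemma}

\begin{proof}
Suppose the first inequality in \eqref{e:comparable} fails for nontrivial static limits. After rescaling there are static limits with $\varrho(0) = 1$ and $\Sigma \cap B_i = \varnothing$, $i \to \infty$. Let $x_i$ maximize $(i/2-|x|)/\varrho(x)$ on $B_{i/2}$. Rescaling at $(x_i,\varrho(x_i))$ and passing to a limit gives a static limit with $\varrho \geq \varrho(0) = 1$. This contradicts \eqref{H}. So \eqref{e:comparable} holds, and in particular every nontrivial static limit has a singular point.

Take static limits whose densities at $0$ tend to $\theta$, and rescale the $i$th so that $\Phi(0,i) \to \theta$. The limit has $\Phi(0,\cdot) \equiv \theta$. It belongs to $\sC$, because $\lim_{r \to \infty}\Phi(x,r)$ is independent of $x$.

If $\bC \in \sC$ and $x \in \Sigma$, then $\Phi(x,\cdot) \equiv \theta$ by the definition of $\theta$. So $\Sigma$ is invariant under dilation about each of its points, and is therefore an affine subspace. Since $(\cdot-x) \hook F = 0$ for all $x \in \Sigma$, parallel transport identifies the connection with a pullback from $S^{d-1}$. The lower density bound on $\Sigma$ and \eqref{e:morrey} give $d \geq 4$. By \eqref{e:comparable}, convergence in $\sC$ implies local Hausdorff convergence of the spines, which gives the last claim.
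\end{proof}

We say that a solution is \emph{$\tau$-close to $\bC$ at $(z,r)$} if its rescaling at $(z,r)$ has two properties. First, $|\varrho - \varrho_{\bC}| \leq \tau$ on $P_{1/\tau}$. Second, on $P_{1/\tau} \cap \{\dist(\cdot,\Sigma) > \tau\}$ it differs from $\bC$ by at most $\tau$ in $C^{\lfloor 1/\tau \rfloor}$, after a time independent bundle isomorphism.

\begin{lemma}\label{l:chain}
Let a static further blowup converge to $\bC \in \sC$. Suppose that $z_j$ is bounded, $r_j \leq 1$, $\varrho(z_j) = O(r_j)$, and $\sup_{r_j \leq r \leq 1} \DD(z_j,r) \to 0$. Then the rescalings at $(z_j,r_j)$ subconverge to a member of $\sC$ whose spine has the same dimension as that of $\bC$.
\end{lemma}

\begin{proof}
For any $r_j' \in [r_j,1]$ the rescalings at $(z_j,r_j')$ are static. Their limit is nontrivial since $\varrho(z_j) = O(r_j')$, and satisfies $\Phi \leq \theta$ by \eqref{e:mono} with $R$ a fixed radius. So there are $\tau_j \to 0$ such that for every $r \in [r_j,1]$ the $j$th solution is $\tau_j$-close at $(z_j,r)$ to a member of $\sC$. For large $j$, the members attached to $r$ and to any $r' \in [r,2r]$ have spines of the same dimension by \eqref{e:comparable}.
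\end{proof}

\subsection{Spines of small codimension}

\begin{lemma}\label{l:seven}
Every $\bC \in \sC$ has $d \geq 7$.
\end{lemma}

\begin{proof}
Suppose $d \leq 6$. Write $x = (p,y) \in \bR^d \times \bR^k$ with spine $\{p=0\}$, and take a static further blowup converging to $\bC$. Push the measure $|v|^2$ on $P_3$ forward to the $(y,t)$-plane. Its mass tends to zero. By the weak type inequality for the parabolic maximal function, there are $(y_j,t_j) \to 0$ such that the mass of $P_r(y_j,t_j)$ is $o(1)r^{k+2}$, uniformly in $r$. Since $k+2 \geq n-4$, the points $z_p = (p,y_j,t_j)$ satisfy
\[
\sup_{|p| \leq 1/2}\ \sup_{r \leq 1}\ \DD(z_p,r) \to 0 .
\]

Fix a large $j$ and consider the solid cylinder $Y = \{(p,r) \mid |p| \leq \frac12,\ \varrho(z_p) \leq r \leq 1\}$. Here $\varrho(z_p)>0$ because the solution is smooth. By Lemma \ref{l:chain}, for each $(p,r) \in Y$ the solution is close at $(z_p,r)$ to a cone with a $k$-dimensional spine. Let $N(p,r)$ be the normal space of this spine and $\nu(p,r) \in N(p,r)$ the normal vector from the spine to the origin. These are determined by $\varrho$ up to errors which tend to zero uniformly with $j$, so using a partition of unity we may take them continuous.

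The bundle $N \to Y$ is trivial. The section $\nu$ does not vanish on the bottom $\{r = \varrho(z_p)\}$, by \eqref{e:comparable}. On the top $\{r=1\}$ and on the side $\{|p| = \frac12\}$ it is close to $p/r$. Thus the boundary sphere of the top carries a map to $S^{d-1}$ of degree one which extends over the union of the side and the bottom. This union is a disc, which is a contradiction.
\end{proof}

By \eqref{e:morrey}, the measure $\mu$ of a cone in $\sC$ therefore gives no mass to the spine. In particular the connection on $S^{d-1}$ is not flat.

\subsection{The normalized sequence}

\begin{prop}\label{p:normalized}
There are a static further blowup $\{A^j\}$ converging to some $\bC \in \sC$, numbers $\ep = \ep_j \to 0$, and $a \geq 0$, such that $\DD(0,1) \geq \ep/4$ and, for $|z| \leq \ep^{-1}$ and $\ep \leq r \leq \ep^{-1}$,
\begin{gather}
\DD(z,r) \leq C \ep\, r^{-a} \max\{r,r^{-1}\}^{1/4}, \label{e:N1}\\
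\Phi(x,t,r) \leq \theta + \ep . \label{e:N2}
\end{gather}
The metric of $A^j$ is $\lambda_j^{-2} g$ with $\lambda_j \leq \ep^{10}$.
\end{prop}

\begin{proof}
Start from a static further blowup converging to a cone in $\sC$ whose spine contains $0$. Rescaling at points which maximize $(\delta_j - |z|)/\varrho(z)$, where $\delta_j \to 0$ slowly, gives a smooth nonflat solution on $\bR^{n+1}$ with bounded curvature. By \eqref{H} it is not static. So there are $\delta_0>0$, $z_j \to 0$ and $r_j \to 0$ with $\DD(z_j,r_j) \geq \delta_0$.

Fix $\delta < \delta_0$. Replace $(z_j,r_j)$ by $(z',r')$ whenever $2r_j \leq r' \leq 1$, $|z'-z_j| \leq \sqrt{r'}$ and $\DD(z',r') \geq \delta$, and repeat for as long as possible. The points remain in $P_5$. Since $v \to 0$ in $L^2_{loc}$, the final radii still tend to zero, and hence so do the final points. Rescale at the final pairs, and let $\eta$ be the limit of the measures $|v|^2$. Then $\eta \neq 0$, and
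\[
f(r) = \sup_z r^{4-n} \eta(P_r(z))
\]
satisfies $f \leq \Lambda$, and $c r^{4-n} \leq f(r) \leq \delta$ for $r \geq 2$.

We now choose a P\'olya peak of $f$. Let
\[
a_\delta = - \limsup_{r \to \infty} \frac{\log f(r)}{\log r} \in [0,n-4], \qquad f_1(r) = r^{a_\delta} f(r).
\]
Choose a large $R_0$ with $f_1(R_0) \geq R_0^{-1/16}$. The function $f_1(r) \min\{r/R_0,R_0/r\}^{1/8}$ is bounded, and is $O(R_0^{-1/8})$ for $r \leq 2$. So it exceeds half its supremum at some $R \geq 2$, and then
\[
f_1(r) \leq 2 f_1(R) \max\{r/R,R/r\}^{1/8} \quad \text{for all } r>0.
\]
Put $\ep = f(R) \leq \delta$ and rescale at $(z,R)$, where $z$ attains half the supremum defining $f(R)$. A sufficiently late member of the resulting sequence satisfies all the stated inequalities, with \eqref{e:N2} following from \eqref{e:mono}. Now let $\delta \to 0$ along a sequence for which $a_\delta \to a$.

The limit of the solutions so obtained is static and has $\Phi \leq \theta$. If it were trivial, then \eqref{e:interior} and \eqref{e:N1} would give $\DD(0,1) \leq C \ep r^{-5}$ for every fixed large $r$ and all large $j$, which is false.
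\end{proof}

From now on $\{A^j\}$ and $\bC$ are as in this proposition. After a fixed rigid motion of $\bR^n$ we write $x = (p,y) \in \bR^d \times \bR^k$, with spine $\{p=0\}$, and put $\sigma = |p|$. Thus for some fixed $R_1$,
\begin{equation}\label{e:N0}
\iint_{B_{R_1} \times (-1,1)} |v|^2 \geq \ep/4 .
\end{equation}
Let $\LL_{\bC}$ be the operator $\LL$ for the connection induced by $\bC$ on endomorphisms. By \eqref{e:interior} and \eqref{e:N1}, $\ep^{-1/2} v$ converges smoothly on $\{\sigma>0\}$ to a solution $v_\infty$ of $\LL_{\bC} v_\infty = 0$. It is bounded on each set $\{\sigma \geq \delta\}$, and
\begin{equation}\label{e:growth}
|v_\infty|^2 \leq C \sigma^{b-d} \quad \text{for } \sigma \geq 1, \qquad \text{where } b = \max\{2,\ d-6-a+\tfrac14\}.
\end{equation}
We will prove both $v_\infty = 0$ and $v_\infty \neq 0$. Throughout, $\kappa = \frac18$.

\section{Uniqueness of the cone across scales}\label{s:drift}

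Lemma \ref{l:chain} allows the cone to drift within $\sC$ as the scale changes. In this section we show that it does not, provided the dissipation decays like a power. This is needed because our linear estimates depend on the spectrum of the cone.

\begin{prop}\label{p:drift}
Given $\tau, \Xi>0$ there is $\ep_0>0$ such that the following holds for all large $j$. If $z \in P_\Xi$, $r \leq 1$, $\varrho(z) \leq 3r$ and
\[
\ep + \DD(z,r') \leq \ep_0 (r/r')^{2+\kappa} \quad \text{for all } r' \in [r,1],
\]
then $A^j$ is $\tau$-close at $(z,r)$ to a translate of $\bC$.
\end{prop}

Given a time interval $I$, we denote averages over $I$ by a bar, and define
\[
\mathsf X(x,r) = r^{2-n} \int \overline{|(\cdot - x) \hook F|^2}\, G_{x,r}, \qquad \mathsf T(x,r) = \ep + r^{6-n} \int \overline{|v|^2}\, e^{-|\cdot - x|/r}.
\]
In this section we compute with the Euclidean metric. Since $\lambda_j \leq \ep^{10}$, this changes the scale invariant identities by $O(\ep)$, which is why $\ep$ is included in $\mathsf T$. For example \eqref{e:ellmono} gives
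\begin{equation}\label{e:avmono}
r \del_r \overline\Phi \geq \tfrac14 \mathsf X - C\, \mathsf T .
\end{equation}

\subsection{A \L ojasiewicz inequality}

We use the \L ojasiewicz-Simon inequality \cite{Simon83,Yang,FM} in the following form. If $\omega_0$ is a Yang-Mills connection on a closed manifold, there are $C$ and $\gamma_0 \in (0,1]$ such that all $\omega$ in a $C^\infty$ neighborhood of $\omega_0$ satisfy
\begin{equation}\label{e:LS}
|\YM(\omega) - \YM(\omega_0)| \leq C \|D_\omega^* F_\omega\|_{L^2}^{1+\gamma_0}.
\end{equation}
By compactness, the constants can be taken uniform over the links of those cones in $\sC$ whose spines have dimension $k$.

\begin{lemma}\label{l:loj}
There are $\vartheta \in (\frac12,1)$ and $\tau_0, C>0$ with the following property. Suppose $A^j$ is $\tau_0$-close at $((x_0,t),r)$ to a cone in $\sC$ whose spine is a $k$-plane through the origin. Suppose that $I \subset (t-r^2,t+r^2)$, and that the vectors $(x_l - x_0)/r$, $1 \leq l \leq k$, are within $\tau_0$ of an orthonormal basis of this plane. Then
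\[
\theta - \overline\Phi(x_0,r) \leq C \Big( \sum_{l=0}^k \int_{2r}^{4r} \mathsf X(x_l,r') \frac{dr'}{r'} + \mathsf T(x_0,r)^{1/2} \Big)^{\vartheta}.
\]
\end{lemma}

\begin{proof}
Normalize $x_0=0$ and $r=1$. We may assume the right side is small. For this proof only, let $V$ be the span of the $x_l$ and write $x = (p,y) \in V^\perp \times V$, $\sigma = |p|$. The fields $p$ and $\del_{y_l}$ are combinations of the fields $x - x_l$ with coefficients of linear growth. So the sum in the statement controls
\[
\delta = \int \Big( \overline{|p \hook F|^2} + \sum_l \overline{|\del_{y_l} \hook F|^2} \Big) e^{-|x|^2/8}.
\]

We first move the Gaussian weight away from the spine. Choose smooth nonnegative functions $\chi_1(\sigma)$, supported in $(1,2)$, and $\chi_2(|y|)$, supported in $\{|y|<1\}$, with
\[
\int_0^\infty (e^{-\sigma^2/4} - \chi_1)\, \sigma^{d-5} d\sigma = 0, \qquad \int_V (e^{-|y|^2/4} - \chi_2) = 0 .
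\]
(If $k=0$ take $\chi_2=1$.) There are a smooth even function $\psi(\sigma)$ and a radial vector field $Y(y)$ on $V$, both with Gaussian decay, such that
\[
(d-4) \psi + \sigma \psi' = e^{-\sigma^2/4} - \chi_1, \qquad \divg Y = e^{-|y|^2/4} - \chi_2 .
\]
Apply \eqref{e:stat} to $X = \psi e^{-|y|^2/4} p + \chi_1 Y$. The trace of $\ip{F_{ac},F_{bc}}$ over $V^\perp$ is $4e - \sum_l |\del_{y_l} \hook F|^2$. All the other terms of $\ip{F_{ac},F_{bc}}\N_a X_b$ are quadratic in $p \hook F$ and $\del_{y_l} \hook F$. Hence
\begin{equation}\label{e:outer}
\overline\Phi(0,1) = \int \overline e\, \chi_1 \chi_2 + O(\delta + \mathsf T^{1/2}).
\end{equation}

On the support of $\chi_1\chi_2$ let $\omega = \omega_{\sigma,y,t}$ be the restriction of the connection to the sphere $\{|p| = \sigma\} \times \{y\}$, viewed on the unit sphere. It is smoothly close to the link $\omega_0$ of the cone. The integral of $e$ over this sphere is at least $\sigma^{d-5} \YM(\omega)$, while $\theta = \YM(\omega_0) \iint \chi_1 \chi_2 \sigma^{d-5} d\sigma\, dy$. Thus by \eqref{e:LS} and Jensen's inequality,
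\[
\theta - \int \overline e\, \chi_1\chi_2 \leq C \Big( \iint \overline{\|D_\omega^* F_\omega\|_{L^2}^2}\, \chi_1 \chi_2 \, d\sigma\, dy \Big)^{(1+\gamma_0)/2}.
\]
The equation $v_b = \N_a F_{ab}$ bounds $D_\omega^*F_\omega$ pointwise by $v$ together with $p \hook F$, $\del_{y_l} \hook F$ and their first derivatives. All derivatives of $F$ are bounded in this region. By interpolation, the last double integral is at most $C_\beta\, \delta^{\beta} + C \mathsf T$ for every $\beta<1$. Taking $\beta$ close to $1$ and using \eqref{e:outer} gives the result.
\end{proof}

\subsection{Proof of Proposition \ref{p:drift}}

It suffices to consider $z_j$ and $r_j$ satisfying the hypotheses with $\ep_0 = \ep_{0,j} \to 0$, and to show that the rescalings at $(z_j,r_j)$ subconverge to a translate of $\bC$. This is clear unless $r_j \to 0$. In that case $z_j$ approaches the spine, and we translate so that $z_j = 0$. We average over $I = (-r_j^2,r_j^2)$.

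The main step is to find $\gamma>0$ such that, if $j$ is large, $R \leq 1$, and $\ell = \log (R/r_j)$ is large, then
\begin{equation}\label{e:decay}
\theta - \overline\Phi(0,R) \leq C \ell^{-1-\gamma}.
\end{equation}
Let $R_0 = R e^{-\ell/16n}$. Averaging over $I$ rather than an interval of length $R^2$ costs a factor $e^{2\ell}$, so the hypothesis and \eqref{e:N1} give $\mathsf T(0,R) \leq C e^{-\kappa \ell}$. Therefore, for $|x| \leq R$,
\[
\sup_{R_0 \leq r \leq R} \mathsf T(x,r) \leq C e^{-\ell/16}, \qquad \sup_{R_0 \leq r \leq 1} \DD((x,0),r) \leq C \ep_{0,j}.
\]
In particular Lemma \ref{l:chain} applies at all of these points and scales.

Let $Z = \{x \mid \varrho(x,0) \leq R_0\}$, which contains $0$. If $|x| \leq R$ and $R_0 < \varrho(x,0) \leq R$, then Lemma \ref{l:chain} and \eqref{e:comparable} give $x'$ with $|x'-x| \leq C \varrho(x,0)$ and $\varrho(x',0) \leq \frac12 \varrho(x,0)$. By iteration,
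\begin{equation}\label{e:nogap}
\dist(x,Z) \leq C \varrho(x,0) \quad \text{if } |x| \leq \tfrac34 R \text{ and } \varrho(x,0) \leq cR.
\end{equation}
Put $R_i = \ell^{10i} R_0$ for $1 \leq i \leq i_*$, where $i_* \geq c\ell/\log \ell$ is the last index with $R_{i} \leq R/10$, and let
\[
\mathcal E_i = \sup \big\{ (\theta - \overline\Phi(x,R_i))_+ \mid x \in Z,\ |x| \leq \tfrac12 R - 3R_{i-1} \big\}.
\]

Let $x_0$ be a point admitted in the definition of $\mathcal E_{i+1}$. At $((x_0,0),R_i)$ the solution is close to a cone whose $k$-dimensional spine contains the origin. By \eqref{e:nogap} there are $x_1,\dots,x_k \in Z$ as in Lemma \ref{l:loj}, and they are admitted in the definition of $\mathcal E_i$. Set
\[
\mathcal E = \theta - \overline\Phi(x_0,R_{i+1}), \qquad \Delta_i = \max_{0 \leq l \leq k} \big( \overline\Phi(x_l,4R_i) - \overline\Phi(x_l,R_i) \big).
\]
By \eqref{e:avmono} and Lemma \ref{l:loj},
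\[
\mathcal E \leq C (\Delta_i + C\ell^{-10})^\vartheta .
\]
On the other hand $|\N_x \overline\Phi(x,r)| \leq C/r$ by \eqref{e:morrey}, so $\overline\Phi(x_0,R_{i+1})$ and $\overline\Phi(x_l,R_{i+1})$ differ by at most $C\ell^{-10}$. Using \eqref{e:avmono} at the point $x_l$ which attains $\Delta_i$, we get
\[
\mathcal E \leq \mathcal E_i - \Delta_i + C \ell^{-10}.
\]
Eliminating $\Delta_i$ gives $\mathcal E_{i+1} + c\, \mathcal E_{i+1}^{1/\vartheta} \leq \mathcal E_i + C\ell^{-10}$. The last term can be absorbed as long as $\mathcal E_{i+1} \geq \ell^{-4}$. It follows that
\[
\mathcal E_{i_*} \leq C i_*^{-\vartheta/(1-\vartheta)} + C \ell^{-4}.
\]
Since $\vartheta > \frac12$, this and \eqref{e:avmono} prove \eqref{e:decay}.

Combining \eqref{e:decay}, \eqref{e:N2} and \eqref{e:avmono} gives $\int_R^1 \mathsf X(0,r)\, dr/r \leq C \ell^{-1-\gamma}$. Applying the Cauchy-Schwarz inequality on dyadic intervals of $\ell$, we obtain
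\[
\int_R^1 \mathsf X(0,r)^{1/2} \frac{dr}{r} \leq C \ell^{-\gamma/2}.
\]
In the radial gauge about $0$, the derivative with respect to $\log r$ of the connection rescaled by $r$ is $x \hook F$. Hence, at some time in $I$, the connections rescaled by $R$ and by $1$ differ by at most $C\ell^{-\gamma/2}$ in $L^2(B_1)$.

Now suppose $R = R_j$ satisfies $R_j/r_j \to \infty$, and let $\bC' \in \sC$ be the limit of the rescalings at $(0,R_j)$. On compact subsets of $B_1$ away from both spines, we have bundle isomorphisms carrying $\bC'$ to within $o(1)$ of $\bC$ in $L^2$. They are bounded in $H^{1,2}$, and their limit is a smooth gauge equivalence. So the curvatures of the two cones blow up on the same set, and $\bC' = \bC$.

Finally, the rescalings at $(0,r_j)$ subconverge to a cone in $\sC$ by Lemma \ref{l:chain}. Letting $R_j/r_j \to \infty$ slowly shows that its blowdown is $\bC$. So it is a translate of $\bC$. \qed

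\section{Linear estimates on the cone}\label{s:linear}

In this section we prove a weighted estimate and a Liouville theorem for $\LL_{\bC}$. Writing one-forms in Cartesian components,
\[
\LL_{\bC} = \del_t - \Delta_y - \del_\sigma^2 - \frac{d-1}{\sigma} \del_\sigma + \frac{1}{\sigma^2} \mathcal B,
\]
where $\mathcal B$ is a self-adjoint elliptic operator on $S^{d-1}$. Write its eigenvalues as $\nu_i^2 - (d-2)^2/4$. All but finitely many $\nu_i$ are nonnegative, and the others are imaginary. We fix
\begin{equation}\label{e:s}
s \in (b, b+\tfrac12) \quad \text{such that } m := \tfrac{s-2}{2} \text{ is not one of the } \nu_i .
\end{equation}
Since $d \geq 7$ and $a \geq 0$, we have
\begin{equation}\label{e:srange}
2 < s < d - \tfrac92 .
\end{equation}

\begin{lemma}\label{l:weighted}
If $w$ is compactly supported in $\{\sigma>0\} \subset \bR^{n+1}$, then
\[
\sum_{i=0}^2 \iint \sigma^{2i-s} |\N^i w|^2 \leq C \iint \sigma^{4-s} |\LL_{\bC} w|^2 .
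\]
\end{lemma}

\begin{proof}
By interior estimates it is enough to bound the term $i=0$. Expand in eigensections of $\mathcal B$, and take the Fourier transform in $(y,t)$, under which $\del_t - \Delta_y$ becomes multiplication by a number $\zeta$ with $\operatorname{Re} \zeta \geq 0$. Put $\sigma = e^{\xi}$ and write a coefficient as $\sigma^{m - (d-2)/2} \varphi(\xi)$. We must show that $\|\varphi\| \leq C \|T \varphi\|$ in $L^2(\bR)$, uniformly in $\zeta$ and $\nu=\nu_i$, where
\[
T\varphi = -\varphi'' - 2m \varphi' + (\nu^2 - m^2) \varphi + \zeta e^{2\xi} \varphi .
\]
If $\nu^2 > m^2$, this follows by taking the real part of $\int T\varphi\, \bar\varphi$.

Fix one of the finitely many remaining $\nu$. For $\zeta=0$ the symbol of $T$ has no real zeros, and the estimate holds. Otherwise we translate in $\xi$ so that $|\zeta| = 1$. For $\varphi$ supported near $-\infty$ the estimate follows from the case $\zeta=0$. For $\varphi$ supported near $+\infty$ it follows from the real and imaginary parts of $\int T\varphi\, \bar\varphi$, which give
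\[
\|\varphi'\|^2 + \|e^\xi \varphi\|^2 \leq C \|\varphi\| \big( \|T\varphi\| + \|\varphi'\| + \|\varphi\| \big).
\]
Using cutoff functions we get $\|\varphi\| \leq C\|T\varphi\| + C \|\varphi\|_{H^1(J)}$ for a fixed bounded interval $J$. If the estimate failed, a limit would therefore give a nonzero $\varphi \in L^2$ with $T\varphi = 0$, for some $|\zeta|=1$. Then $\sigma^m \varphi$ solves the modified Bessel equation of order $\nu$ in the variable $\sqrt\zeta\, \sigma$. Its behavior as $\sigma \to \infty$ makes it a multiple of $K_\nu(\sqrt\zeta\, \sigma)$. Since $m>0$, $\varphi$ is then not square integrable at $-\infty$, a contradiction.
\end{proof}

\begin{lemma}\label{l:liouville}
Let $\LL_{\bC} w = 0$ on $\{\sigma>0\} \subset \bR^{n+1}$. Suppose that $|w|^2 \leq C\sigma^{b-d}$ for $\sigma \geq 1$, and that $\iint_{P_2(z)} \sigma^{-s} |w|^2 \leq C$ for all $z$ with $\sigma(z)=0$. Then $w=0$.
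\end{lemma}

\begin{proof}
Write a coefficient of $w$ as $\sigma^{-(d-2)/2} f(\sigma,y,t)$. For each $\sigma$ the function $f$ is bounded, and its Fourier transform $\hat f$ in $(y,t)$ is a tempered distribution with
\[
\hat f'' + \sigma^{-1} \hat f' - \nu^2 \sigma^{-2} \hat f = \zeta \hat f .
\]
Away from the origin of frequency space, $\sqrt\zeta$ is smooth and has positive real part. There $\hat f = c_1 I + c_2 K$, where $I = I_\nu(\sqrt\zeta\,\sigma)$, $K = K_\nu(\sqrt\zeta\,\sigma)$, and the distributions
\[
c_1 = \sigma(\hat f' K - \hat f K'), \qquad c_2 = \sigma(\hat f I' - \hat f' I)
\]
do not depend on $\sigma$.

Pair these with a test function compactly supported away from the origin. Average over $\sigma \in [\sigma_0,2\sigma_0]$ against a fixed smooth function of $\sigma/\sigma_0$, and integrate by parts to remove the derivative from $\hat f$. As $\sigma_0 \to \infty$, $K$ and its derivatives decay exponentially, so $c_1=0$. As $\sigma_0 \to 0$, $I$, $\sigma I'$ and their frequency derivatives remain bounded, while the local mean square of $f$ is $O(\sigma_0^{2m})$ uniformly in $(y,t)$. So $c_2=0$.

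Thus $\hat f$ is supported at the origin, and the bounded function $f$ depends on $\sigma$ alone. It is a combination of $\sigma^{\pm \nu}$, or of $1$ and $\log \sigma$ if $\nu = 0$. Integrability at $\sigma=0$ leaves only $f = c\sigma^\nu$ with $\nu > m$. But $|f| \leq C\sigma^{(b-2)/2}$ at infinity and $b<s$, so $c=0$.
\end{proof}

\section{Comparison of time slices}\label{s:compare}

In this section we estimate the difference between $A(t)$ and a fixed slice $A(t_0)$, where $A = A^j$. Near the spine $t - t_0$ is enormous compared with the natural time scale, so the two connections may differ by a large gauge transformation. We remove it with a linear version of the Donaldson-DeTurck trick, which remains well defined in the region of large curvature.

\subsection{The intertwiner}

Let $\varpi$ be a smooth function comparable to $e^{-\dist(0,\cdot)}$ with $|\N \varpi| + |\N^2 \varpi| \leq C\varpi$. By \eqref{e:N1} and \eqref{e:morrey}, $\iint |v|^2 \varpi \leq C\ep$ over any bounded time interval. By the maximal inequality there is $t_0 = t_{0,j} \in (-6,-5)$ with
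\begin{equation}\label{e:t0}
\sup_{r \leq 4}\ r^{-2} \iint_{|t-t_0|<r^2} |v|^2 \varpi \leq C \ep .
\end{equation}
A superscript $0$ denotes evaluation at time $t_0$, and $z^0 = (x,t_0)$ for $z=(x,t)$. In particular $\int |v^0|^2\varpi \leq C\ep$.

Give $\End E$ the connection $\N u = \N^{A(t)} \circ u - u \circ \N^{A(t_0)}$, whose curvature is $\FF u = Fu - uF^0$. For $t \geq t_0$ define
\[
\del_t u = \Delta u, \quad u(t_0) = \mathrm{Id}, \qquad w = \N u, \qquad q = \tr (1 - u^*u).
\]
By the maximum principle $u$ has operator norm at most $1$. So $1-u^*u$ and $1-uu^*$ lie between $0$ and $q$. Write $\dot u = \del_t u$. Commuting derivatives and using \eqref{e:energy} gives
\begin{equation}\label{e:ueq}
\begin{gathered}
\LL w = u v^0, \qquad \N_a w_b - \N_b w_a = \FF_{ab} u, \qquad (\del_t - \Delta) q = 2|w|^2, \\
\del_t w = \N \dot u + vu, \qquad (\del_t - \Delta) \dot u = 2 v_a w_a = 2 \N_a (v_a u).
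\end{gathered}
\end{equation}
The quantities $w$, $q$ and $\dot u$ vanish at $t_0$. Put $\rho(z) = \min\{\varrho(z),\varrho(z^0),1\}$ and
\begin{align*}
\fe &= \rho^{-s} \big( |w|^2 + \rho^2 |\N w|^2 + \rho^{-2} q \big), \\
\fw &= |\FF u|^2 + q \big( |F|^2 + |F^0|^2 \big) + |F^0| |w|^2 .
\end{align*}
Since $s>2$ we have $\fw \leq C \fe$. We extend $w$, $q$, $\fe$ and $\fw$ by zero to $t<t_0$.

\begin{lemma}\label{l:basic}
On any bounded time interval,
\begin{equation}\label{e:L2}
\sup_t \int \big( |w|^2 + |\dot u|^2 + |\dot u| \big) \varpi + \iint |\N \dot u|^2 \varpi \leq C\ep, \qquad \sup_t \int q \varpi^2 \leq C \iint |w|^2 \varpi^2 .
\end{equation}
Moreover, for $r \leq 4$ and $\delta>0$,
\begin{equation}\label{e:crude}
\iint_{P_r(z)} \big( r^{-2}|w|^2 + \fw \big) \leq C r^{n-2}, \qquad \iint_{P_r(z) \cap \{\rho \geq \delta r\}} \fe \leq C_\delta\, r^{n-s}.
\end{equation}
\end{lemma}

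\begin{proof}
Testing the divergence form of the equation for $\dot u$ against $\varpi \dot u$ bounds $\dot u$ and $\N \dot u$ in $L^2$. The formula for $\del_t w$ then bounds $w$. The $L^1$ bound for $\dot u$ follows from Kato's inequality $(\del_t - \Delta)|\dot u| \leq 2|v||w|$. Testing the equation for $q$ against $\varpi^2$ completes \eqref{e:L2}.

Let $\chi$ be a cutoff function at scale $r$. Testing the equation for $q$ against $\chi$ gives $\iint_{P_r} |w|^2 \leq Cr^n$. Since $\dot u = \N_a w_a$,
\[
\int \chi^2 |\dot u|^2 = - \frac12 \int \chi^2 \del_t |w|^2 + \int \chi^2 \ip{w,vu} - 2 \int \chi \N_a \chi \ip{w_a,\dot u},
\]
and with \eqref{e:morrey} this gives $\iint_{P_r} |\dot u|^2 \leq Cr^{n-2}$. At each time, the Weitzenb\"ock formula for $w$ and an integration by parts using the boundedness of $u$ give, respectively,
\begin{align*}
\int \chi^4 |\N w|^2 &\leq C \int \chi^4 \big( |\dot u|^2 + |\FF|^2 + |\FF||w|^2 \big) + Cr^{-2} \int \chi^2 |w|^2, \\
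\int \chi^4 |w|^4 &\leq C \int \chi^4 |\N w|^2 + Cr^{-2} \int \chi^2 |w|^2 .
\end{align*}
We absorb $|\FF||w|^2$ by Young's inequality, and obtain $\iint_{P_r} (|\N w|^2 + |w|^4) \leq Cr^{n-2}$. These bounds and \eqref{e:morrey} imply \eqref{e:crude}.
\end{proof}

By \eqref{e:L2}, $\ep^{-1/2} \dot u \to 0$ in $L^1_{loc}$. Hence, by \eqref{e:ueq} and interior estimates,
\begin{equation}\label{e:wlimit}
\ep^{-1/2} w \to w_\infty(t) = \int_{t_0}^t v_\infty \quad \text{in } L^2_{loc}(\{\sigma>0\}), \quad t \geq t_0,
\end{equation}
where on the right $t_0$ stands for $\lim t_{0,j}$.

\subsection{The main estimate}

We use the usual nested grid of dyadic parabolic cubes, scaled so that a cube $Q$ of \emph{size} $r_Q \in \{1,\frac12,\frac14,\dots\}$ has parabolic diameter $r_Q$. We denote its center by $z_Q$.

\begin{prop}\label{p:main}
Given $\Xi>0$, for large $j$ there is a finite family $\cS$ of cubes, whose sizes tend to zero uniformly as $j \to \infty$, such that each $S \in \cS$ meets $\{\rho \leq r_S\}$ and
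\[
\mathsf W := \iint_{P_\Xi \setminus \bigcup \cS} \fe + \sum_{S \cap P_\Xi \neq \varnothing} r_S^{n-s} \leq C\ep .
\]
The constant depends only on $\Xi$, $\bC$, $s$, and the constants in \eqref{e:morrey} and \eqref{e:N1}. If $v_\infty=0$, then $\mathsf W = o(\ep)$.
\end{prop}

\begin{proof}
We will choose in turn a large integer $L$, a small $\tau$, a large power $K$ of two, a small $\tau'$, and a small $\ep_0$. Constants depend on these only as indicated.

Call a cube $Q$ \emph{active} if it meets $P_{\Xi+1} \cap \{t \geq t_0\} \cap \{\rho \leq r_Q\}$. Every cube containing an active cube is active. Set
\[
\DD(Q) = \ep + \DD(z_Q,4r_Q) + \DD(z_Q^0,4r_Q),
\]
and call $Q$ \emph{quiet} if $\DD(Q') \leq \ep_0 (r_Q/r_{Q'})^{2+\kappa}$ for every cube $Q' \supseteq Q$. An active cube is \emph{good} if it is quiet and $A$ is $\tau$-close to one and the same translate of $\bC$ at $(z_Q,r_Q)$ and at $(z_Q^0,r_Q)$.

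Let $\cS$ be the family of maximal active cubes which are not good, and $\GG$ the family of active cubes not contained in a member of $\cS$. All cubes in $\GG$ are good, and all cubes in $\GG \cup \cS$ have size at least $c\sqrt{\ep}$. Since $A^j \to \bC$, the sizes of the members of $\cS$ tend to zero.

Fix a small dyadic $\delta$. If $\tau \leq \delta$, then by \eqref{e:comparable} a good cube $Q$ contains at most $C\delta^{-k-2} \leq \delta^{-k-2-\kappa}$ active cubes of size $\delta r_Q$. By iteration, for every cube $Q'$,
\begin{equation}\label{e:count}
\# \{ Q \in \GG \cup \cS \mid Q \subset Q',\ r_Q = r \} \leq C (r_{Q'}/r)^{k+2+\kappa}.
\end{equation}

For $Q \in \GG$ of size $r$, define inner and outer regions
\[
I_Q = Q \cap \{2^{-3L} r \leq \rho \leq 2^{-2L} r\}, \qquad O_Q = P_{3r}(z_Q) \cap \{2^{-4L} r \leq \rho \leq 2^{-L} r\}.
\]
Let $\Omega = P_{\Xi+1} \setminus \bigcup \cS$, and let $\mathcal N$ be the union of $\Omega$ and the sets $P_{3r_Q}(z_Q) \cap \{\rho \geq 2^{-4L} r_Q\}$, $Q \in \GG$. We localize with the weight $h(z) = (\Xi + 1 - |z|)_+^{s+2}$, and write $h_Q = \sup_Q h$. It satisfies
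\begin{equation}\label{e:h}
h(z') \leq C h(z) + C |z-z'|^{s+2}.
\end{equation}
Finally, put
\[
\Gamma = \sum_{S \in \cS} h_S r_S^{n-s} = \Gamma_1 + \Gamma_2, \qquad \mathsf V = \sum_{Q \in \GG} \iint_{O_Q} \rho^{4-s} |v^0|^2, \qquad \mathsf R = \iint_{P_{\Xi+6}} \rho^{s+2} \fe,
\]
where $\Gamma_1$ is the sum over the quiet members of $\cS$ and $\Gamma_2$ the sum over the others. We divide the proof into three lemmas.

\begin{lemma}\label{l:neck}
If $L$ is large and $\tau$ is small, then $\iint_{\mathcal N} h \fe \leq C_L (\Gamma + \mathsf V + \mathsf R)$.
\end{lemma}

\begin{proof}
Fix $Q \in \GG$, and let $\sigma$ denote the distance to the spine of the translate attached to $Q$. On $O_Q$, if $\tau$ is small depending on $L$, then $\rho$ is comparable to $\sigma$ by \eqref{e:comparable}. Moreover, applying the two bundle isomorphisms to the two factors of $\End E$, we see that $\LL$ is a small perturbation of $\LL_{\bC}$ there. So Lemma \ref{l:weighted} holds for $\LL$ and forms supported in $O_Q$.

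Multiplying a function of $\log \sigma$ by a cutoff function at scale $r_Q$, we get $\psi$, supported in $O_Q$ and equal to $1$ on $I_Q$, with
\[
\sigma |\N \psi| + \sigma^2 \big( |\N^2 \psi| + |\del_t \psi| \big) \leq C/L .
\]
Apply Lemma \ref{l:weighted} to $\psi w$, using $\LL w = uv^0$ for $t>t_0$ and $w(t_0)=0$. Then test $(\del_t - \Delta) q = 2|w|^2$ against $\psi^2 \sigma^{-s}$, noting that $-\Delta \sigma^{-s} = s(d-2-s)\sigma^{-s-2}$ is positive. Together these give
\begin{equation}\label{e:localest}
\iint_{I_Q} \fe \leq \frac{C}{L} \iint_{O_Q} \fe + C \iint_{O_Q} \rho^{4-s} |v^0|^2 .
\end{equation}

Each point of $\Omega \cap \{t \geq t_0\}$ with $\rho \leq 2^{-3L}$ lies in at least $L$ of the sets $I_Q$, and each point lies in at most $CL$ of the sets $O_Q$. On $O_Q$ we have $h_Q \leq Ch + C_L \rho^{s+2}$ by \eqref{e:h}. Multiplying \eqref{e:localest} by $h_Q/L$ and summing, we find
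\[
\iint_\Omega h\fe \leq \frac{C}{L} \iint_{\mathcal N} h \fe + C_L (\mathsf V + \mathsf R).
\]

Next let $S \in \cS$. The cubes of $\GG$ which are at least as large as $S$ contribute to $\mathcal N \cap S$ only points with $\rho \geq 2^{-4L} r_S$. The smaller ones are counted by \eqref{e:count}. Since $n-s > k+2+\kappa$, \eqref{e:crude} gives $\iint_{\mathcal N \cap S} \fe \leq C_L r_S^{n-s}$. Hence $\iint_{\mathcal N} h\fe \leq \iint_\Omega h \fe + C_L \Gamma$. All the integrals are finite because $A$ is smooth, and the lemma follows by taking $L$ large.
\end{proof}

A quiet cube can fail to be good only because the spine has moved between the two times. Such a displacement is visible at larger scales, and this lets us absorb these cubes.

\begin{lemma}\label{l:displace}
If $\tau'$ and $\ep_0$ are small, depending on $K$, then
\[
\Gamma_1 \leq C_\tau K^{s+4+\kappa-d} \iint_{\mathcal N} h\fe + C_{\tau,K}\, \mathsf R .
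\]
\end{lemma}

\begin{proof}
Let $S \in \cS$ be quiet, and rescale so that $r_S=1$. Its parent is good, so $\varrho(z_S)$ and $\varrho(z_S^0)$ are both at most $3$. By Proposition \ref{p:drift}, $A$ is $\tau'$-close at $(z_S,1)$ and $(z_S^0,1)$ to translates of $\bC$ by bounded vectors $p_1,p_2 \in \bR^d$. Since $S$ is not good, $|p_1-p_2| \geq c_\tau$.

The function $|F_{\bC}|^2$ on $\bR^d$ is nonzero and homogeneous of degree $-4$. So none of its directional derivatives vanishes identically. Let
\[
U_S = P_K(z_S) \cap \{\rho \geq cK\} \cap \{t \geq t_0\},
\]
where $c>0$ depends only on $\bC$. By Taylor expansion, if $K$ is large and $\tau'$ is small, the mean square of $|F|^2 - |F^0|^2$ over $U_S$ is at least $c_\tau K^{-10}$. On the other hand,
\[
\big| |F|^2 - |F^0|^2 \big| \leq \big| |Fu|^2 - |uF^0|^2 \big| + Cq\rho^{-4} \leq C \rho^{-2} |\N w| + C q \rho^{-4},
\]
and the square of the right side is at most $C \rho^{s-6} \fe$. Restoring the scale, we conclude that
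\[
r_S^{n-s} \leq C_\tau K^{s+2-n} \iint_{U_S} \fe .
\]

The cube of size $Kr_S$ containing $S$ belongs to $\GG$, and we may assume $2^{-4L} \leq c$. So $U_S \subset \mathcal N$. On $U_S$ the function $\rho$ is comparable to $Kr_S$. Hence by \eqref{e:count} each point lies in at most $CK^{k+2+\kappa}$ of the sets $U_S$, and by \eqref{e:h} we have $h_S \leq Ch + C\rho^{s+2}$ on $U_S$. Summing over $S$ gives the result.
\end{proof}

\begin{lemma}\label{l:sources}
One has $\Gamma_2 = o(\ep)$ and $\mathsf V \leq C_L \ep$. If $v_\infty=0$ then $\mathsf V = o(\ep)$.
\end{lemma}

\begin{proof}
For dyadic $r$ let $\mathsf S_r = r^{n-s} \sum \DD(Q)$, summed over the cubes in $\GG \cup \cS$ of size $r$. We claim that
\begin{equation}\label{e:Sr}
\mathsf S_r \leq C \ep r .
\end{equation}
If $b>2$, then \eqref{e:count}, \eqref{e:N1} and \eqref{e:s} give
\[
\mathsf S_r \leq C\ep\, r^{d-2-s-\kappa-a-1/4} = C \ep\, r^{b-s+7/2-\kappa} \leq C\ep r .
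\]
If $b=2$, then $s<\frac52$ and we use the total dissipation instead. The cylinders $P_{4r}(z_Q)$ have bounded overlap. The cylinders $P_{4r}(z_Q^0)$ have overlap at most $Cr^{-2}$, which is compensated by \eqref{e:t0}. So $\mathsf S_r \leq C\ep r^{4-s} + C \ep r^{d-2-s-\kappa}$, and \eqref{e:Sr} holds again.

By \eqref{e:interior}, the cubes of size $r$ contribute at most $C_L \mathsf S_r$ to $\mathsf V$. If $v_\infty=0$, then for each fixed $r$ they contribute $o(\ep)$, since the sets $O_Q$ stay away from the spine. With \eqref{e:Sr} this proves both claims about $\mathsf V$.

If $S \in \cS$ is not quiet, there is $Q' \in \GG \cup \cS$ containing $S$ with $(r_S/r_{Q'})^{2+\kappa} < \DD(Q')/\ep_0$. By \eqref{e:count}, the sum of $r_S^{n-s}$ over all $S$ attached in this way to a given $Q'$ is at most
\[
C_{\ep_0}\, r_{Q'}^{n-s}\, \DD(Q')^{\beta}, \qquad \beta = \frac{d-2-s-\kappa}{2+\kappa}.
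\]
By \eqref{e:srange}, $\beta>1$. The numbers $\DD(Q')$ are bounded by \eqref{e:morrey}, and tend to zero for each fixed size. So \eqref{e:Sr} and dominated convergence give $\Gamma_2 = o(\ep)$.
\end{proof}

The exponent of $K$ in Lemma \ref{l:displace} is negative by \eqref{e:srange}. Choosing $K$ large and combining the three lemmas, we obtain
\begin{equation}\label{e:combined}
\mathsf W \leq C(\mathsf V + \mathsf R) + o(\ep),
\end{equation}
with $C$ independent of $\tau'$ and $\ep_0$. The energy estimate for $\LL w = uv^0$, applied on cylinders of radius comparable to $\rho$, gives
\begin{equation}\label{e:R}
\mathsf R \leq C \iint_{P_{\Xi+7}} \big( \rho^2 |w|^2 + q + \rho^6 |v^0|^2 \big).
\end{equation}
This is at most $C\ep$ by Lemma \ref{l:basic}, which proves the first assertion.

Now suppose $v_\infty=0$, so that $w_\infty=0$. The first assertion and \eqref{e:crude} show that for every $\Xi'$ and $\delta$,
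\[
\iint_{P_{\Xi'} \cap \{\rho \leq \delta\}} |w|^2 \leq C_{\Xi'} \delta^s \ep + o(\ep).
\]
So $\ep^{-1/2} w \to 0$ in $L^2$ on bounded sets. As $\iint |w|^2 \varpi \leq C\ep$, it follows that $\iint |w|^2 \varpi^2 = o(\ep)$, and then $\int q \varpi^2 = o(\ep)$ by \eqref{e:L2}. The last term of \eqref{e:R} is $o(\ep)$ on $\{\rho \geq \delta\}$ and at most $C\delta^6\ep$ elsewhere. Thus $\mathsf R = o(\ep)$, and \eqref{e:combined} gives $\mathsf W = o(\ep)$.
\end{proof}

\section{Existence of smooth blowup limits}\label{s:proofs}

In this section we derive the contradiction which proves Theorem \ref{t:local}, and then deduce the results of the introduction. The last ingredient is a form of the local energy identity in which every term is quadratic in the difference between the two time slices.

\begin{lemma}\label{l:relative}
If $\phi \geq 0$ is smooth and compactly supported in $\{t>t_0\}$, then
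\[
\iint \phi |v|^2 \leq C_\phi \iint_{\operatorname{supp} \phi} \big( \fw + |v|\, \fw^{1/2} + |v^0||w| + |v^0||\dot u| + |F^0||w||\dot u| \big).
\]
\end{lemma}

\begin{proof}
Let $J_a = \ip{uF^0_{ab},w_b}$. By \eqref{e:ueq},
\[
\divg J = \ip{w_a F^0_{ab},w_b} + \ip{uv^0,w} + \tfrac12 \big( |Fu|^2 - |uF^0|^2 - |\FF u|^2 \big).
\]
Therefore $e - e^0 = \divg J + O(\fw + |v^0||w|)$. Since $\iint \del_t \phi\, e^0 = 0$, \eqref{e:energy} gives
\[
\iint \phi |v|^2 = \iint \N_a \phi \big( \del_t J_a - \ip{F_{ab},v_b} \big) + \iint \del_t \phi\ O(\fw + |v^0||w|).
\]
Next,
\[
\del_t J_a = \ip{\dot u F^0_{ab},w_b} + \ip{uF^0_{ab},\N_b \dot u} + \ip{uF^0_{ab},v_b u}.
\]
The first term is bounded by $C|F^0||w||\dot u|$. In the second we integrate by parts. The Hessian of $\phi$ drops out because $F^0_{ab}$ is skew, leaving terms bounded by $C|F^0||w||\dot u| + C|v^0||\dot u|$. Writing $uF^0 = Fu - \FF u$, the third term equals $\ip{F_{ab},v_b} + O(|v|(q|F| + |\FF u|))$, and this error is at most $C|v|\fw^{1/2}$.
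\end{proof}

\begin{proof}[Proof of Theorem \ref{t:local}]
Assume \eqref{H}. We first show that $v_\infty = 0$. By Proposition \ref{p:main}, \eqref{e:wlimit} and Fatou's lemma, $\iint_{P_3} \sigma^{-s} |w_\infty|^2 \leq C$. Let $\chi \in C_0^\infty((-1,1))$, and let $*$ denote convolution in time. On $P_2$ we have $\chi * v_\infty = \chi' * w_\infty$, and so
\[
\iint_{P_2} \sigma^{-s} |\chi * v_\infty|^2 \leq C_\chi .
\]
The bounds \eqref{e:N1} and \eqref{e:N2} are uniform in the base point. Hence the same estimate holds, with the same constant, about every point of spacetime with $\sigma=0$. By \eqref{e:growth} and Lemma \ref{l:liouville}, $\chi * v_\infty = 0$ for every $\chi$. Thus $v_\infty = 0$.

The second part of Proposition \ref{p:main} now applies. Using $|w|^2 + \fw \leq C\fe$ outside the cubes of $\cS$, and \eqref{e:crude} inside them, we obtain
\[
\iint_{P_\Xi} \big( |w|^2 + \fw \big) = o(\ep) \quad \text{for every } \Xi.
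\]
By \eqref{e:L2} and interpolation between $L^1$ and $H^{1,2}$, also $\iint_{P_\Xi} |\dot u|^2 = o(\ep)$.

The Fefferman-Phong inequality \cite{Fefferman} states that if $\int_{B_r} V^2 \leq \Lambda r^{n-4}$ on all balls, then $\int |V| f^2 \leq C \int |\N f|^2$ for all compactly supported $f$. With \eqref{e:morrey} and \eqref{e:L2} it gives $\iint_{P_\Xi} |F^0||\dot u|^2 \leq C\ep$. Hence
\[
\iint_{P_\Xi} |F^0||w||\dot u| \leq C \ep^{1/2} \Big( \iint_{P_\Xi} \fw \Big)^{1/2} = o(\ep).
\]
By the Cauchy-Schwarz inequality, every other term on the right side of Lemma \ref{l:relative} is $o(\ep)$ as well. Taking $\phi = 1$ on $B_{R_1} \times (-1,1)$ contradicts \eqref{e:N0}. So \eqref{H} is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:seq}]
Pass to a subsequence so that the regularity scales converge locally uniformly and the measures $|\del_t A^i|^2$ converge to a finite measure $\eta$. Let $\Sigma$ be the zero set of the limiting regularity scale in $M \times (-1,0)$, and let
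\[
\Sigma' = \Big\{ z \in \Sigma \ \Big|\ \liminf_{r \to 0} r^{4-n} \eta(P_r(z)) > 0 \Big\}.
\]
By the Vitali covering lemma $\Sigma'$ has $\sigma$-finite $(n-4)$-dimensional parabolic measure, and it is empty if $\eta=0$. If $z \in \Sigma \setminus \Sigma'$, a diagonal argument gives $r_j \to 0$ and a subsequence along which $\DD(z,r_j) \to 0$ and $\varrho(z)/r_j \to 0$. Theorem \ref{t:local} applies to the rescalings at $(z,r_j)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:finite}]
Suppose (1) fails, and consider a blowup sequence based at $(x_0,T)$. By \eqref{e:mono}, $\Phi(x_0,T-r^2,r)$ has a limit as $r \to 0$. It follows, again from \eqref{e:mono}, that
\begin{equation}\label{e:selfsim}
2t v + x \hook F \to 0 \quad \text{in } L^2_{loc}(\bR^n \times (-\infty,0)).
\end{equation}
Fix $z \in \bR^n \times (-\infty,0)$. By \eqref{e:selfsim} and \eqref{e:morrey}, $\limsup_j \DD(z,r) \leq C_z r^2$ for small $r$. If $\varrho(z) \to 0$ along a subsequence, then Theorem \ref{t:local} applies to the rescalings at $(z,r_j)$ with $r_j \to 0$ slowly, and gives (1).

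So the curvatures are locally uniformly bounded on $\bR^n \times (-\infty,0)$, and a subsequence converges smoothly. By \eqref{e:selfsim} the limit satisfies the soliton equation. Since $x_0$ is singular, (b) gives $\Phi(x_0,T-r^2,r) \geq \ep_*$ for all small $r$. By \eqref{e:morrey} this inequality passes to the limit, which is therefore not flat.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:all}]
If the maximal time is finite then the curvature is unbounded, and Theorem \ref{t:finite} applies. Otherwise $\int_0^\infty \int_M |v|^2 < \infty$. If the curvature is bounded, then (c) gives smooth subconvergence to a Yang-Mills connection on $M$. If $|F|(x_i,t_i) \to \infty$, then $t_i \to \infty$, and we apply Theorem \ref{t:seq} to $A^i(t) = A(t_i + \frac12 + t)$. For this sequence $\Sigma$ is nonempty and $\Sigma'$ is empty, so an entire Yang-Mills connection bubbles off.
\end{proof}

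\end{document}
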